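\documentclass{amsart}
\usepackage{amsmath,amssymb}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\z}{\mathbf z}
\newcommand{\sE}{\mathsf E}
\newcommand{\sH}{\mathsf H}
\newcommand{\sM}{\mathsf M}
\newcommand{\sP}{\mathsf P}
\newcommand{\sS}{\mathsf S}
\newcommand{\sT}{\mathsf T}
\newcommand{\sW}{\mathsf W}
\newcommand{\oprod}{\mathop{\overrightarrow{\prod}}\limits}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\pexp}{pexp}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\sh}{sh}

\title{An Elliptic Deformation of $A_{N-1}$ Spherical DAHA at Arbitrary Level}
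\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Arthamonov and Shakirov deformed the level $K=2$ module of the $A_1$ spherical DAHA, with its $SL(2,\Z)$ action, by two elliptic parameters, and conjectured that the deformation comes from affine Laumon space. We construct such a deformation in type $A_{N-1}$ for all $N$ and all $K$, and prove that its $S$-matrix consists of values of the $K$-theory character of affine Laumon space. The proof rests on a factorization of this character, for generic $q,t$, into an ordered product over rational slopes. The factorization also proves Shiraishi's bispectral and Poincar\'e duality conjectures and Shakirov's elliptic Cherednik--Macdonald--Mehta identities.
\end{abstract}
\maketitle

\section{Introduction}

The spherical double affine Hecke algebra (DAHA) of type $A_{N-1}$ is generated by symmetric Laurent polynomials and Macdonald difference operators, and $SL(2,\Z)$ acts on it by automorphisms \cite{Ch05}. On a suitable branch of the curve $t^Nq^K=1$ it has a module of dimension $\binom{K+N-1}{N-1}$, in which these automorphisms become conjugations by two matrices $S$ and $T$. The entries of $S$ are values of Macdonald polynomials \cite{Kir}, and the two matrices are the modular data of refined Chern--Simons theory \cite{AgS}.

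For $N=K=2$, Arthamonov and Shakirov \cite{AS} deformed this picture by two elliptic parameters $p,s$, on which $SL(2,\Z)$ acts by monomial substitutions. They gave a projective representation by explicit $3\times3$ matrix difference operators, an algebra with countably many generators, and an equivariant matrix representation of that algebra. They also conjectured that their formulas are specializations of the $K$-theory character of affine Laumon space, also called the non-stationary Ruijsenaars function \cite{Shi,LNS}. Their proofs depend on $K=2$, as is stressed in \cite{MMS}. Away from this level, Shakirov \cite{Sha} conjectured an integral counterpart of the braid relation for $N=2$ and proved it to first order in $p$. Other recent results on the character concern its Toda limit $t\to0$ \cite{DK} and its stationary limit $s\to1$ \cite{Kor}.

In this paper we remove both restrictions $N=2$ and $K=2$, and we prove the relation to affine Laumon space. Everything is derived from one formula. Let $Y_iX_i=qX_iY_i$, let $X_{i+N}=pX_i$ and $Y_{i+N}=sY_i$, and put $Z_i^{(a,b)}=q^{ab/2}X_i^aY_i^b$. We show that the normalized character, with all $X$'s written to the left of all $Y$'s, is
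\begin{equation}\label{eq:intro}
\varphi(X,p|Y,s)=\oprod_{v}\ \prod_{i=1}^N\prod_{j>i}E\big(Z_j^v/Z_i^v\big),\qquad
E(z)=\frac{(z;q)_\infty(qz;q)_\infty}{(tz;q)_\infty(qz/t;q)_\infty}.
\end{equation}
Here $v$ runs over pairs of coprime positive integers in order of increasing slope. Cutting the product at $v=(1,1)$ gives the braid relation. At level $K$ each factor becomes a finite matrix. For $N=K=2$ these matrices commute, which explains the closed formulas of \cite{AS}.

Ordered products over slopes are familiar from the $R$-matrix of the elliptic Hall algebra \cite{BS,Neg}, from the wall-crossing operators of Okounkov and Smirnov \cite{OS}, and from the scattering diagram of the punctured torus \cite{Bou}. These works suggested the shape of \eqref{eq:intro}, and the cyclicity argument in its proof imitates the calculus of traces of intertwiners \cite{EV}. We use none of their results.

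Section \ref{sec:prelim} recalls the undeformed module. In Section \ref{sec:action} we construct the elliptic representation of $SL(2,\Z)$ for every $N$ and $K$ (Theorem \ref{th:modular}), and in Section \ref{sec:algebra} an algebra with an equivariant matrix representation (Theorem \ref{th:hom}). Section \ref{sec:laumon} is the core of the paper. It proves \eqref{eq:intro} (Theorem \ref{th:factor}), deduces Shiraishi's dualities, and identifies our $S$-matrix with the character (Theorem \ref{th:laumon}). In Section \ref{sec:rankone} we take $N=2$: we recover the matrices of \cite{AS}, prove their conjecture in a corrected form, and prove the conjecture of \cite{Sha}. Section \ref{sec:conclusion} lists what remains open.

\section{Preliminaries}\label{sec:prelim}

\subsection{Elliptic parameters}
As in \cite{AS}, let $\mathbf R$ be the ring of functions of $(Q,p,s)\in(\C^\times)^3$ that are holomorphic on some open dense subset. Two such functions are identified if they agree on an open dense subset. For $v=(a,b)\in\Z^2$ write $\z^v=p^as^b$. An element $g\in SL(2,\Z)$ acts on $\mathbf R$ by the substitution $\widehat\delta_g:\z^v\mapsto\z^{gv}$, which fixes $Q$. Put $A=(1,0)$, $B=(0,1)$ and
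\[
\alpha=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad
\beta=\begin{pmatrix}1&0\\1&1\end{pmatrix},\qquad
\sigma=\alpha^{-1}\beta\alpha^{-1}=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.
\]

Primitive vectors in an open half-plane are ordered counterclockwise. In a product $\overrightarrow\prod$ the factors stand from left to right in this order. A \emph{Farey pair} is a pair $(u,w)$ of integer vectors with $\det(u,w)=1$, which we identify with the matrix having these columns. Starting from $(A,B)$, the moves $(u,w)\mapsto(u,u+w)$ and $(u,w)\mapsto(u+w,w)$ produce every primitive vector of the first quadrant.

We treat $E(z)$ and $G(z)=(qz;q)_\infty/(qz/t;q)_\infty$ as power series:
\[
E(z)=\exp\sum_{k\ge1}c_k\frac{z^k}k,\quad c_k=\frac{(1-t^k)(1-q^kt^{-k})}{q^k-1},\qquad
G(z)=\exp\sum_{k\ge1}\frac{q^k(t^{-k}-1)}{1-q^k}\frac{z^k}k .
\]

\subsection{Macdonald polynomials}
Fix $N\ge2$. Let $\Lambda$ be the ring of symmetric Laurent polynomials in $x_1,\dots,x_N$ with $x_1\cdots x_N=1$. It is generated by the elementary functions $e_1,\dots,e_{N-1}$. Put $\chi_k=\sum_{i,j}(x_i/x_j)^k$. For a weight $\lambda$ of $SL_N$ let $\xi_\lambda=q^\lambda t^\rho$ be the point with coordinates $q^{\lambda_i-|\lambda|/N}t^{(N+1)/2-i}$. For $I\subset\{1,\dots,N\}$ define the weight $\nu_I$ by $x^{\nu_I}=\prod_{i\in I}x_i$. The Macdonald operators are
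\[
D_r\phi(x)=\sum_{|I|=r}d_I(x)\,\phi(q^{\nu_I}x),\qquad
d_I(x)=\prod_{i\in I,\,j\notin I}\frac{t^{1/2}x_i-t^{-1/2}x_j}{x_i-x_j}.
\]
They preserve $\Lambda$, and the monic Macdonald polynomials satisfy $D_rP_\lambda=e_r(\xi_\lambda)P_\lambda$. The denominators of $P_\lambda$ are products of factors $1-q^at^j$ with $0\le a<\lambda_1-\lambda_N$ and $0<j<N$ \cite[Ch.~VI]{Mac}.

\begin{lemma}\label{lem:newton}
For $0<r<N$ there are finitely many $h'_l,h''_l\in\Lambda$, with coefficients in $\mathbb Q(q^{1/2N})$, such that
\[
\sum_lh'_l(x)\,h''_l(q^{\nu_I}x)=q^{(\nu_I,\nu_I)/2}x^{\nu_I}\qquad\text{whenever }|I|=r.
\]
\end{lemma}
\begin{proof}
We have $(q^k-1)\sum_{i\in I}x_i^k=q^{kr/N}\sum_i(q^{\nu_I}x)_i^k-\sum_ix_i^k$. By Newton's identities, $x^{\nu_I}$ is a universal polynomial in the sums $\sum_{i\in I}x_i^k$.
\end{proof}
For $N=2$ the left hand side can be taken to be
\begin{equation}\label{eq:newton2}
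\frac{q^{1/4}e_1(q^{\nu_I}x)-q^{-1/4}e_1(x)}{q^{1/2}-q^{-1/2}}.
\end{equation}

\subsection{The level $K$ module}
Fix $K\ge1$. Working \emph{at level $K$} means working over $\mathbf k=\C(Q)$ with
\[
q^{1/2N}=Q,\qquad t^{1/2}=e^{\pi\mathrm i/N}Q^{-K}.
\]
Then $t^Nq^K=1$, while $q^at^j\ne1$ for $0<|j|<N$, so every $P_\lambda$ is defined. For $N=2$ this is the specialization $t=-q^{-K/2}$ of \cite{AS}. All matrices below are indexed by the set $\mathcal P_K$ of dominant weights with $\lambda_1-\lambda_N\le K$. Put
\[
\sP_{\mu\lambda}=P_\lambda(\xi_\mu),\qquad \sT=\diag(\sT_\mu),\qquad \sT_\mu=q^{(\mu,\mu)/2}t^{(\mu,\rho)},
\]
and let $\mathsf C$ be the permutation matrix of $\lambda\mapsto\lambda^*=-w_0\lambda$. The following result is known.

\begin{proposition}[{\cite[\S5]{Kir}, \cite{AgS}}]\label{prop:kir}
The matrix $\sP$ is invertible. The matrix $\sS=\sT\sP\sT\sP^{-1}\sT$ equals $\sP\Delta$ with $\Delta$ diagonal, and $\sS^2\propto\mathsf C$. Thus $\alpha\mapsto\sT^{-1}$, $\beta\mapsto\sP\sT\sP^{-1}$, $\sigma\mapsto\sS$ is a projective representation of $SL(2,\Z)$.
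\end{proposition}
Kirillov proves the modular relations at the points $Q=e^{\pi\mathrm i/N(K+kN)}$, $k=1,2,\dots$, where $t=q^k$ and $\sP$ is regular. The assertions above are identities between rational functions of $Q$, so they follow from these infinitely many cases.

Choose matrices $\sM(g)$ for this representation, so that $\sM(g)\sM(g')=c(g,g')\sM(gg')$ with $c(g,g')\in\mathbf k^\times$. Write ${}^gm=\sM(g)m\sM(g)^{-1}$. For $h\in\Lambda$ and a primitive vector $v=gA$ set
\[
[h]_v={}^g\diag\big(h(\xi_\mu)\big).
\]
This does not depend on the choice of $g$, because $\sT$ is diagonal. Let $\ev:\Lambda\to\mathbf k^{\mathcal P_K}$ be evaluation at the points $\xi_\mu$.

\begin{lemma}\label{lem:ev}
We have $\ev\circ D_r=[e_r]_B\circ\ev$. For every Farey pair $(u,w)$,
\begin{equation}\label{eq:recmat}
[e_r]_{u+w}=\sum_l[h'_l]_u\,[e_r]_w\,[h''_l]_u .
\end{equation}
\end{lemma}
\begin{proof}
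Let $\mu\in\mathcal P_K$ and $\mu+\nu_I\notin\mathcal P_K$. Either $\mu_{i-1}=\mu_i$ for some $i\in I$ with $i-1\notin I$, or $\mu_1-\mu_N=K$ with $1\in I$ and $N\notin I$. In both cases $d_I(\xi_\mu)=0$. Hence $\ev\circ D_r=\mathsf D\circ\ev$, where $\mathsf D_{\mu,\mu+\nu_I}=d_I(\xi_\mu)$. Applying this to the $P_\lambda$ gives $\mathsf D=\sP[e_r]_A\sP^{-1}=[e_r]_B$.

Since $\sT_{\mu+\nu}/\sT_\mu=q^{(\nu,\nu)/2}\xi_\mu^\nu$, Lemma \ref{lem:newton} gives $\sT^{-1}\mathsf D\sT=\sum_l[h'_l]_A\mathsf D[h''_l]_A$. This is \eqref{eq:recmat} for $(A,B)$. Conjugation by $\sM(g)$ with $g=(u,w)$ gives the general case.
\end{proof}

\section{Action of $SL(2,\Z)$}\label{sec:action}

In this section and the next we work at level $K$.

\subsection{Ordered products}
\begin{definition}
For a primitive vector $v$, and for primitive $u,w$ with $\det(u,w)>0$, put
\[
\sE_v(z)=\exp\Big(\sum_{k\ge1}\frac{c_k}k\,\frac{z^k}{1-z^k}\,[\chi_k]_v\Big),\qquad
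\sW_{u,w}=\oprod_{u<v<w}\sE_v(\z^v).
\]
We abbreviate $\sE_v=\sE_v(\z^v)$ and $\sW(p,s)=\sW_{A,B}\in\Mat(\mathbf k)[[p,s]]$.
\end{definition}
Cutting the product at $A+B$ gives
\begin{equation}\label{eq:cut}
\sW(p,s)={}^\alpha\sW(p,ps)\;\sE_{A+B}(ps)\;{}^\beta\sW(ps,s).
\end{equation}

\begin{lemma}\label{lem:wall}
Each diagonal entry of the diagonal matrix $\sE_A(z)$ is a finite product of factors $(q^at^bz;z)_\infty^{\pm1}$. In particular it is meromorphic for $Q\in\C^\times$ and $|z|<1$.
\end{lemma}
\begin{proof}
In $\Z[q^{\pm1},t^{\pm1}]$ we have
\[
(1-t)\sum_{i,j}q^{\mu_i-\mu_j}t^{j-i}\equiv(1-t^N)\sum_it^{1-i}\equiv0\pmod{(1-q,\;1-q^Kt^N)}.
\]
Hence there is one Laurent polynomial $m_\mu$ with integer coefficients such that $c_k\chi_k(\xi_\mu)=m_\mu(q^k,t^k)$ for all $k$ at level $K$. A monomial $q^at^b$ of $m_\mu$ contributes the factor $(q^at^bz;z)_\infty^{-1}$.
\end{proof}

Let $\C^\circ\subset\C^\times$ be the cofinite set of $Q$ at which $\sP$ is finite and invertible.

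\begin{proposition}\label{prop:cont}
The product $\sW(p,s)$ converges for small $p,s$ and extends to a meromorphic function on $\C^\circ\times\{|p|<1,\,|s|<1\}$. For generic $(Q,p)$ it is holomorphic near $s=0$ and equals $1$ at $s=0$. The same holds with $p$ and $s$ exchanged.
\end{proposition}
\begin{proof}
Let $Q$ range over a relatively compact open subset of $\C^\circ$, and fix $r<1$.

\emph{Step 1.} A primitive vector $v=(a,b)$ with $a,b>0$ equals $gA$ for a positive word $g$ in $\alpha,\beta$ of length less than $a+b$. Hence $\|\sE_v-1\|\le C^{a+b}|p^as^b|$ for small $p,s$, with $C$ independent of $v$. The sum of these bounds is finite, so the product converges to a bounded holomorphic function on some bidisc $|p|,|s|<2\varepsilon$.

\emph{Step 2.} The matrix $U=\sE_{A+B}(ps)\,{}^\beta\sW(ps,s)$ is holomorphic and bounded for $|p|\le r$, $|s|\le\varepsilon$, and equals $1$ at $s=0$. Expand $\sW=\sum w_b(p)s^b$ and $U=\sum U_b(p)s^b$. Then $w_0=1$, and \eqref{eq:cut} becomes
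\[
\big(1-p^b\Ad\sM(\alpha)\big)w_b=\sum_{c<b}p^c\,{}^\alpha w_c\,U_{b-c}.
\]
There is $b_0$ such that the operator on the left has a uniformly bounded inverse for $b>b_0$ and $|p|\le r$. Let $d(Q,p)$ be the product of its determinants for $1\le b\le b_0$. Then all $d\,w_b$ are holomorphic, and for $b>b_0$
\[
\|d\,w_b\|\le C'\sum_{c<b}\varepsilon^{c-b}\|d\,w_c\| .
\]
So these norms grow at most geometrically, and $d\,\sW$ is holomorphic for $|p|<r$ and $|s|<\varepsilon'$, for some $\varepsilon'>0$. Expanding in $p$ and using the last factor of \eqref{eq:cut} instead of the first, we get the same conclusion with $p$ and $s$ exchanged.

\emph{Step 3.} Iterating \eqref{eq:cut} $n$ times writes $\sW$ as a finite product of matrices $\sE_v$ and ${}^g\sW(\z^u,\z^w)$, where $g=(u,w)$ and the coordinates of $u+w$ add up to at least $n+2$. On the bidisc $|p|,|s|<r$ both $|\z^u|$ and $|\z^w|$ are less than $r$, and the one of larger total degree is less than $r^{n/2}$. For large $n$, Step 2 and Lemma \ref{lem:wall} show that every factor is meromorphic on this bidisc.
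\end{proof}

For a Farey pair $g=(u,w)$ we have $\sW_{u,w}={}^g\sW(\z^u,\z^w)$, and any cone can be cut into finitely many Farey cones. Therefore every $\sW_{u,w}$ is meromorphic on the connected region $|\z^u|,|\z^w|<1$, and its determinant is not identically zero. By analytic continuation, on this region
\begin{equation}\label{eq:concat}
\sW_{u,w}=\sW_{u,v}\,\sE_v\,\sW_{v,w}\qquad(u<v<w).
\end{equation}

\subsection{The modular operators}
The group $SL(2,\Z)$ does not preserve the bidisc, so we need matrices defined on all of $(\C^\times)^3$. Let $F=-F$ be a finite set of primitive vectors. On each component of the open dense set where $|\z^v|\neq1$ for all $v\in F$, the vectors $v\in F$ with $|\z^v|<1$ lie in an open half-plane. List them as $v_1<\dots<v_n$ and put
\[
\Omega(v_i)=\sE_{v_1}\sW_{v_1,v_2}\sE_{v_2}\cdots\sW_{v_{i-1},v_i}\sE_{v_i},\qquad
\Omega(-v_i)=\Omega(v_i)\,\sE_{v_i}^{-1}.
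\]
By \eqref{eq:concat}, enlarging $F$ multiplies all these matrices on the left by a common factor. Hence the invertible matrix
\[
\Pi(u,w)=\Omega(u)^{-1}\Omega(w)\in\Mat(\mathbf R)
\]
does not depend on the set $F$ containing $u$ and $w$.

\begin{lemma}\label{lem:cocycle}
For primitive $u,v,w$ and $g\in SL(2,\Z)$,
\[
\Pi(u,v)\Pi(v,w)=\Pi(u,w),\qquad {}^g\big(\widehat\delta_g\Pi(u,w)\big)=\Pi(gu,gw).
\]
Moreover $\Pi(u,-u)$ commutes with every $[h]_u$.
\end{lemma}
\begin{proof}
For the first identity use one set $F$ containing all three vectors. The second holds because $g$ preserves orientation and ${}^g\big(\widehat\delta_g\sE_v\big)=\sE_{gv}$. Finally, $\Pi(u,-u)$ equals $\sE_u^{-1}$ or $\sE_{-u}$ according to the region, and $[\chi_k]_{-u}=[\chi_k]_u$ because $\chi_k(\xi_{\mu^*})=\chi_k(\xi_\mu)$.
\end{proof}

\begin{definition}
Define operators on $\mathbf R^{\mathcal P_K}$ by
\[
\widehat\sM(g)=\Pi(A,gA)\,\sM(g)\circ\widehat\delta_g ,
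\]
and put $\widehat D_A=\widehat\sM(\alpha)$, $\widehat D_B=\widehat\sM(\beta^{-1})$, $\widehat S=\widehat\sM(\sigma^{-1})$.
\end{definition}

\begin{theorem}\label{th:modular}
For all $N\ge2$ and $K\ge1$ we have $\widehat\sM(g)\widehat\sM(g')=c(g,g')\widehat\sM(gg')$. In particular, up to factors independent of $p$ and $s$,
\[
\widehat D_A\widehat D_B\widehat D_A\propto\widehat D_B\widehat D_A\widehat D_B\propto\widehat S,\qquad \widehat S^4\propto\mathrm{Id}.
\]
Explicitly, $\widehat D_A\propto\sT^{-1}\circ\widehat\delta_{(p,s)\mapsto(p,ps)}$ and $\widehat S\propto\Pi(A,-B)\,\sS^{-1}\circ\widehat\delta_{(p,s)\mapsto(1/s,p)}$, where
\begin{equation}\label{eq:chambers}
\Pi(A,-B)=\begin{cases}\sW(p,s),&|p|<1,\ |s|<1,\\ (\sW_{-B,A}\,\sE_A)^{-1},&|p|<1<|s|.\end{cases}
\end{equation}
In both regions $\Pi(A,-B)$ tends to $1$ as $p\to0$ for generic $(Q,s)$.
\end{theorem}
\begin{proof}
By Lemma \ref{lem:cocycle},
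\[
\widehat\sM(g)\widehat\sM(g')=\Pi(A,gA)\,\Pi(gA,gg'A)\,\sM(g)\sM(g')\circ\widehat\delta_{gg'}=c(g,g')\widehat\sM(gg').
\]
The explicit formulas are read off from the definition with $F=\{\pm A,\pm B\}$. The limit follows from Proposition \ref{prop:cont}, since $\sW_{-B,A}$ is a constant conjugate of $\sW(1/s,p)$.
\end{proof}

\section{The algebra and its matrix representation}\label{sec:algebra}

Let $\sH\subset\Mat(\mathbf k)$ be generated by all $[h]_A$ and $[h]_B$. This is the image of the spherical DAHA in its level $K$ module. As $\sP$ is invertible, $\Lambda$ separates the points $\xi_\mu$. So $\sH$ contains $\sT$ and $\sP\sT\sP^{-1}$, and is stable under $m\mapsto{}^gm$.

\begin{definition}
Take one copy $\sH^{(u)}=\{m^{(u)}:m\in\sH\}$ of $\sH$ for each primitive vector $u$. Let $\mathcal A$ be the free product of these $\mathbf k$-algebras modulo the relations
\begin{equation}\label{eq:glue}
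[h]_u^{(u)}=[h]_u^{(-u)},\qquad h\in\Lambda .
\end{equation}
\end{definition}
This definition involves neither $p$ nor $s$. For $N=2$ write $\mathcal O_v^{(u)}=[e_1]_v^{(u)}$, so that $\mathcal A$ is generated by the two families $\mathcal O_A^{(u)}$ and $\mathcal O_B^{(u)}$.

\begin{proposition}
The rule $g\cdot m^{(u)}=({}^gm)^{(gu)}$ defines an action of $SL(2,\Z)$ by automorphisms of $\mathcal A$. Identifying all the copies gives an equivariant quotient isomorphic to $\sH$. For $N=2$, the subalgebra $\mathcal A'$ generated by the elements $\mathcal O_u^{(u)}$ is invariant, and the action on it factors through $PSL(2,\Z)$.
\end{proposition}
\begin{proof}
The rule is an action on the free product, and $g$ takes relation \eqref{eq:glue} for $u$ to the same relation for $gu$. These relations become trivial when the copies are identified. For $N=2$ we have $\mathsf C=1$, so $-1$ sends $\mathcal O_u^{(u)}$ to $\mathcal O_u^{(-u)}=\mathcal O_u^{(u)}$.
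\end{proof}
For example, if $N=2$ and $w=\alpha u$, then \eqref{eq:newton2} and \eqref{eq:recmat} give
\[
\alpha\cdot\mathcal O_A^{(u)}=\mathcal O_A^{(w)},\qquad
\alpha\cdot\mathcal O_B^{(u)}=\frac{Q\,\mathcal O_B^{(w)}\mathcal O_A^{(w)}-Q^{-1}\mathcal O_A^{(w)}\mathcal O_B^{(w)}}{Q^2-Q^{-2}} .
\]

\begin{theorem}\label{th:hom}
For all $N\ge2$ and $K\ge1$, the formula $\Psi(m^{(u)})=\Pi(A,u)\,m\,\Pi(A,u)^{-1}$ defines a homomorphism of $\mathbf k$-algebras $\Psi:\mathcal A\to\Mat(\mathbf R)$ such that
\[
\Psi(g\cdot a)=\widehat\sM(g)\,\Psi(a)\,\widehat\sM(g)^{-1}\qquad\text{for all }a\in\mathcal A,\ g\in SL(2,\Z).
\]
\end{theorem}
\begin{proof}
The formula is a homomorphism on each copy. It respects \eqref{eq:glue} because $\Pi(A,-u)=\Pi(A,u)\Pi(u,-u)$ and the last factor commutes with $[h]_u$. By Lemma \ref{lem:cocycle}, $\widehat\sM(g)\Psi(m^{(u)})\widehat\sM(g)^{-1}$ is the conjugate of ${}^gm$ by $\Pi(A,gA)\Pi(gA,gu)=\Pi(A,gu)$.
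\end{proof}

\begin{remark}
Our presentation differs from that of \cite{AS}, whose $q$-Serre relations make $\Psi(\mathcal O_B^{(B)})$ tridiagonal. For $N=2$ and $K\ge3$ this matrix is not tridiagonal. Indeed, it equals $\sW\mathsf D\sW^{-1}$ with $\mathsf D=[e_1]_B$, and its coefficient of $ps$ is $c_1[\sT^{-1}\mathsf D^2\sT,\mathsf D]$. The $(0,3)$ entry of this coefficient is $c_1\mathsf D_{01}\mathsf D_{12}\mathsf D_{23}(qt-q^2t)\ne0$.
\end{remark}

\section{Relation to affine Laumon space}\label{sec:laumon}

In this section $q,t$ are generic unless we say otherwise.

\subsection{The characters}
For an array $\theta=(\theta_{ik})_{i<k}$ of nonnegative integers put
\[
\psi_k(\theta|y)=\prod_{i<j\le k}\frac{(ty_j/y_i;q)_{\theta_{ik}}}{(qy_j/y_i;q)_{\theta_{ik}}}
\prod_{i\le j<k}\frac{(q^{1-\theta_{jk}}y_j/ty_i;q)_{\theta_{ik}}}{(q^{-\theta_{jk}}y_j/y_i;q)_{\theta_{ik}}},\qquad
y_j^{(k)}=q^{-\sum_{a>k}\theta_{ja}}y_j .
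\]
Note that $\psi_k$ depends only on the $k$-th column of $\theta$. For a finite interval $J\subset\Z$ define
\begin{equation}\label{eq:f}
f_J(x|y)=\sum_\theta\prod_{k\in J}\Big(\psi_k\big(\theta|y^{(k)}\big)\prod_{i<k}(x_k/x_i)^{\theta_{ik}}\Big),
\end{equation}
where all indices lie in $J$. We expand it as a power series in the ratios $x_{i+1}/x_i$ and $y_{i+1}/y_i$. We use three results of Noumi and Shiraishi \cite{NS} (see also \cite[\S2.1]{LNS}), stated for $J=[1,n]$ and $y_i=t^{n-i}q^{\lambda_i}$.
\begin{enumerate}
\item[(i)] The series $x^\lambda f_J(x|y)$ is a joint eigenfunction of the $GL_n$ Macdonald operators with eigenvalues $e_r(y)$. In particular, the operators $\sum_i\prod_{j\ne i}\frac{1-t^{\pm1}x_i/x_j}{1-x_i/x_j}T_{q,x_i}^{\pm1}$ have eigenvalues $\sum_iy_i^{\pm1}$ on it.
\item[(ii)] If $\lambda$ is a partition, this series is $P_\lambda(x)$.
\item[(iii)] The series $f_J(x|y)/\prod_{i<j}G(x_j/x_i)$ is symmetric under $x\leftrightarrow y$.
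\end{enumerate}

The affine character $f(x,p|y,s)$ is the periodic version of \eqref{eq:f}. The index $k$ runs over $[1,N]$, the other indices run over $\Z$, and
\[
x_{i+N}=px_i,\qquad y_{i+N}=sy_i,\qquad\theta_{i+N,k+N}=\theta_{ik},\qquad \theta_{ik}=0\ \text{ for }k-i\gg0 .
\]
Each factor is invariant under a simultaneous shift of its indices by $N$, so one may restrict $i$ to $[1,N]$ instead of $k$. In that form, \cite[Theorem 3.2]{LNS} identifies $f$ with Shiraishi's sum over $N$-tuples of partitions
\[
f^{\widehat{\mathfrak{gl}}_N}\big(p^{\delta/N}x,p^{1/N}\big|s^{\delta/N}y,s^{1/N}\big|q,q/t\big),\qquad\delta=(N-1,\dots,1,0),
\]
which is the $K$-theory character of affine Laumon space \cite{Shi}. Its normalized version is
\[
\varphi(x,p|y,s)=f(x,p|y,s)\Big/\prod_{i=1}^N\prod_{j>i}G(x_j/x_i).
\]

\subsection{Factorization in finitely many variables}
Let $\mathbb T$ be the quantum torus with generators $X_i^{\pm1},Y_i^{\pm1}$ for $i\in\Z$. Here $Y_iX_i=qX_iY_i$, and generators with different indices commute. The elements $Z_i^{(a,b)}=q^{ab/2}X_i^aY_i^b$ satisfy $Z_i^vZ_i^w=q^{-\det(v,w)/2}Z_i^{v+w}$. So $SL(2,\Z)$ acts on $\mathbb T$ by $g(Z_i^v)=Z_i^{gv}$.

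Give $X_{i+1}/X_i$ and $Y_{i+1}/Y_i$ degree one, and let $\mathbb L$ be the degree completion of the subalgebra they generate. Matrices $g$ with nonnegative entries act continuously on $\mathbb L$. We also use finite sums of products of elements of $\mathbb T$ and $\mathbb L$. A series in $x,y$ is turned into an operator by substituting $X,Y$ and writing the $X$'s on the left. With this convention put
\[
F_J=f_J(X|Y),\qquad G_J=\prod_{i<j}G(X_j/X_i),\qquad\Phi_J=G_J^{-1}F_J,\qquad E_{v,J}=\prod_{i<j}E(Z_j^v/Z_i^v),
\]
where $i,j\in J$.

\begin{proposition}\label{prop:finite}
We have $\Phi_J=\oprod_{A<v<B}E_{v,J}$.
\end{proposition}
\begin{proof}
We omit $J$ and write $Z_i=Z_i^{A+B}$. The main step is the identity
\begin{equation}\label{eq:triangle}
\Phi=\alpha(\Phi)\,E_{A+B}\,\beta(\Phi).
\end{equation}
It is a reformulation of \cite[Proposition 4.2]{LNS}, and we give a direct proof. Put
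\[
\zeta(z)=\frac{E(qz)}{E(z)}=\frac{(1-tz)(1-qz/t)}{(1-z)(1-qz)},\qquad
a_i(X)=\prod_{j<i}\zeta\Big(\frac{X_i}{X_j}\Big),\qquad b_i(X)=\prod_{j>i}\zeta\Big(\frac{X_j}{X_i}\Big).
\]
Set $Y_i=t^{n-i}T_{q,x_i}$ and conjugate the two operators in (i) by $G_J$. Using $G(qz)/G(z)=(1-qz/t)/(1-qz)$ we obtain
\begin{align}
\Phi^{-1}\Big(\sum a_i(X)Y_i\Big)\Phi&=\sum Y_i,\tag{a}\\
\Phi^{-1}\Big(\sum b_i(X)Y_i^{-1}\Big)\Phi&=\sum Y_i^{-1}.\tag{b}
\end{align}
By (iii), the anti-automorphism $X_i\leftrightarrow Y_i$ fixes $\Phi$. It turns (a) into
\begin{equation}
\Phi^{-1}\Big(\sum X_i\Big)\Phi=\sum X_i\,a_i(Y).\tag{c}
\end{equation}
Taking the commutators of (a) and of (b) with (c) gives
\begin{align}
\Phi^{-1}\Big(\sum a_i(X)Z_i\Big)\Phi&=\sum Z_i\,a_i(Y),\tag{d}\\
\Phi^{-1}\Big(\sum b_i(X)Z_i^{A-B}\Big)\Phi&=\sum Z_i^{A-B}a_i(Y).\tag{e}
\end{align}

Let $M=\alpha(\Phi)^{-1}\Phi\,\beta(\Phi)^{-1}$. The map $\alpha$ fixes $X_i$ and sends $Y_i$ to $Z_i$, while $\beta$ fixes $Y_i$ and sends $X_i$ to $Z_i$. Combining $\alpha$ applied to (a), then (d), then $\beta$ applied to (c), we see that $M$ commutes with $\sum Z_i$. Write $M=\sum_dX^dM_d(Z)$. Then $M_d(Z)\sum_i(q^{d_i}-1)Z_i=0$ for every $d$, so $M=M(Z)$ is a series in the $Z_i$ alone.

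Next, combining $\alpha$ applied to (c), then (c), then $\beta$ applied to (e), we get
\[
\Big(\sum X_i\,a_i(Z)\Big)M=M\Big(\sum b_i(Z)X_i\Big).
\]
Comparing the terms containing $X_i$ gives $a_i(Z)M(Z)=(b_iM)(Z_1,\dots,qZ_i,\dots,Z_n)$. These equations have a unique power series solution with constant term $1$, and $\prod_{i<j}E(Z_j/Z_i)$ is such a solution. This proves \eqref{eq:triangle}.

Now iterate \eqref{eq:triangle}. Since $f_J=1$ when all $x$-ratios vanish, (iii) shows that every nonconstant monomial of $\Phi$ has positive degree both in $X$ and in $Y$. So for $g=(u,w)$, all terms of $g(\Phi)-1$ have degree at least the sum of the coordinates of $u+w$. The remaining factors $g(\Phi)$ therefore tend to $1$.
\end{proof}

\subsection{Passing to the periodic case}
Let $\mathbb T_N$ be the quantum torus on the indices $1,\dots,N$ with central elements $p^{\pm1},s^{\pm1}$ adjoined. Cut $\Z$ into the blocks $(mN,mN+N]$. On the subalgebra of $\mathbb T$ belonging to the $m$-th block define a homomorphism to $\mathbb T_N$, written with a bar, by
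\[
\overline X_{i+mN}=p^mX_i,\qquad\overline Y_{i+mN}=s^mY_i .
\]
A monomial of $\mathbb T$ is a product $\prod_mU_m$ over the blocks. Define a linear map $\tau:\mathbb T\to\mathbb T_N$ by multiplying the blocks in decreasing order:
\[
\tau\Big(\prod_mU_m\Big)=\cdots\overline U_1\,\overline U_0\,\overline U_{-1}\cdots .
\]
Give the $2N$ elements $\overline X_{i+1}/\overline X_i$ and $\overline Y_{i+1}/\overline Y_i$ degree one, and complete the algebra they generate. Then $\tau$ extends to $\mathbb L$ and preserves degrees. Let $\sh$ be the shift of all indices by $+N$. The map $\tau$ is not multiplicative, but it has the following properties.
\begin{enumerate}
\item[(T1)] $\tau(UV)=\tau(U)\tau(V)$ if every block met by $U$ lies above every block met by $V$.
\item[(T2)] $\tau(UV)=\tau(V\sh(U))$ for $U\in\mathbb L$.
\item[(T3)] For fixed $v$, the map $\tau$ is multiplicative on series in the $Z_i^v$.
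\end{enumerate}
Property (T1) is clear, and (T3) holds because the elements $\overline Z{}_i^v$ commute. For (T2), both sides equal $\cdots\overline U_1\overline V_1\overline U_0\overline V_0\cdots$ on monomials. The shift produces no power of $p$ or $s$, because $U$ is a product of ratios.

\begin{lemma}\label{lem:period}
Let $H(z)$ be a power series with constant term $1$, and let $v\neq0$ have nonnegative coordinates. Put
\[
H_J=\prod_{i<j,\ i,j\in J}H(Z_j^v/Z_i^v),\qquad \widehat H=\prod_{i=1}^N\prod_{j>i}H\big(\overline Z{}_j^v/\overline Z{}_i^v\big).
\]
Work modulo terms of degree greater than $D$, and let $U\in\mathbb L$. Then for large $L$ the element $U'=H_{(-L,0]}^{-1}\,U\,H_{(-L,N]}$ does not depend on $L$, and $\tau(U')=\tau(U)\widehat H$.
\end{lemma}
\begin{proof}
Only factors with $j-i\le D$ matter, and $U$ involves only indices greater than some $-M\le0$. The factors with $j\le-M$ commute with $U$ and cancel. So $U'$ does not depend on $L$ once $L\ge M+D$. By (T2),
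\[
\tau(U')=\tau\big(U\,H_{(-L,N]}\,H_{(-L+N,N]}^{-1}\big)=\tau(UV),\qquad
V=\prod_{-L<i\le-L+N}\ \prod_{i<j\le i+D}H(Z_j^v/Z_i^v).
\]
For large $L$ all blocks met by $V$ lie below those met by $U$. Thus $\tau(UV)=\tau(U)\tau(V)$ by (T1), and $\tau(V)=\widehat H$ by (T3).
\end{proof}

Denote by $\widehat E_v$ the product $\widehat H$ for $H=E$, and by $\widehat G$ the product $\widehat H$ for $H=G$ and $v=A$.

\begin{theorem}\label{th:factor}
For every $N$,
\[
f(X,p|Y,s)=\widehat G\oprod_{A<v<B}\widehat E_v .
\]
Equivalently, formula \eqref{eq:intro} holds.
\end{theorem}
\begin{proof}
We work modulo terms of degree greater than $D$ and compute $\tau(U)$ in two ways, where $U=F_{(-L,0]}^{-1}F_{(-L,N]}$ and $L$ is large.

By Proposition \ref{prop:finite}, $F_J=G_JE_{v_1,J}\cdots E_{v_r,J}$ for a finite increasing list $v_1,\dots,v_r$ independent of $J$. Start from $1$ and apply Lemma \ref{lem:period} to these factors in turn. This gives $\tau(U)=\widehat G\,\widehat E_{v_1}\cdots\widehat E_{v_r}$.

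For the second computation, sum over the $k$-th column only and put
\[
R_k=\sum_\theta\ \prod_{-L<i<k}(X_k/X_i)^{\theta_{ik}}\ \psi_k(\theta|Y).
\]
Moving $\prod_j(X_a/X_j)^{\theta_{ja}}$ to the left past $\psi_k(\theta|Y)$, where $a>k$, replaces $Y_j$ by $q^{-\theta_{ja}}Y_j$. Hence \eqref{eq:f} says that $F_{(-L,k]}=R_{-L+1}\cdots R_k$. It follows that
\[
U=R_1\cdots R_N=\sum_\theta X^{d}\prod_{k=1}^N\psi_k\Big(\theta\,\Big|\,\big(q^{-\sum_{k<a\le N}\theta_{ja}}Y_j\big)_j\Big),\qquad X^d=\prod_{k=1}^N\prod_{i<k}(X_k/X_i)^{\theta_{ik}} .
\]
Here $\theta$ consists of the columns $1,\dots,N$. Only entries with $k-i\le D$ contribute, so the bound $i>-L$ can be dropped. Extend $\theta$ periodically.

In $\tau(X^dY^e)$, the variable $\overline Y_j$ stands to the left of the variables $\overline X$ from lower blocks. Restoring the normal order multiplies $\overline Y_j$ by $q^{\sum_{m\ge1}d_{j-mN}}$. Since $d_i=-\sum_{a=1}^N\theta_{ia}$ for $i\le0$, we get for every $j\le N$
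\[
\sum_{m\ge1}d_{j-mN}=-\sum_{m\ge1}\sum_{a=1}^N\theta_{j,a+mN}=-\sum_{a>N}\theta_{ja}.
\]
So $\tau$ turns the argument of $\psi_k$ into $\overline Y{}^{(k)}$, and $\tau(U)=f(X,p|Y,s)$.
\end{proof}

\begin{corollary}[Conjecture 1.5 of \cite{Shi}]
For every $N$, the series $\varphi$ is invariant under $(x,p)\leftrightarrow(y,s)$ and under $t\mapsto q/t$.
\end{corollary}
\begin{proof}
The anti-automorphism $X_i\leftrightarrow Y_i$, $p\leftrightarrow s$ exchanges $\widehat E_{(a,b)}$ with $\widehat E_{(b,a)}$ and reverses the order of factors, so it fixes the product. The series $E$ is invariant under $t\mapsto q/t$.
\end{proof}

\subsection{Difference operators and the $S$-matrix}
Now take $J=[1,N]$ and omit it from the notation. Theorem \ref{th:factor} involves only ratios. So we may read it in the quantum torus of $SL_N$, spanned by $X^\nu Y^{\nu'}$ for weights $\nu,\nu'$, with $Y^{\nu'}X^\nu=q^{(\nu,\nu')}X^\nu Y^{\nu'}$. We complete this torus as before and let $Y^\nu$ act on $x^\lambda$ by the scalar $\xi_\lambda^\nu$. For $h\in\Lambda$, the element $h(Z^v)$ is obtained from $h$ by replacing $x^\nu$ with $q^{ab(\nu,\nu)/2}X^{a\nu}Y^{b\nu}$. The group acts by $g(h(Z^v))=h(Z^{gv})$. For primitive $v$ in the closed first quadrant put
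\[
h_v=F_{<v}\,h(Z^v)\,F_{<v}^{-1},\qquad F_{<v}=G_J\oprod_{A<w<v}E_w .
\]
Then $h_A=h(X)$. Also $(e_r)_B=F\,e_r(Y)F^{-1}=D_r$ by Proposition \ref{prop:finite} and (i).

\begin{lemma}\label{lem:recop}
For every Farey pair $(u,w)$ in the closed first quadrant,
\begin{equation}\label{eq:recop}
(e_r)_{u+w}=\sum_l(h'_l)_u\,(e_r)_w\,(h''_l)_u .
\end{equation}
Consequently each $h_v$ is a difference operator preserving $\Lambda$. At level $K$ it satisfies $\ev\circ h_v=[h]_v\circ\ev$.
\end{lemma}
\begin{proof}
By Proposition \ref{prop:finite}, $F_{<A+B}=\alpha(F)$, so $(e_r)_{A+B}=\alpha(D_r)$. The map $\alpha$ multiplies the $I$-th term of $D_r$ on the left by $q^{(\nu_I,\nu_I)/2}X^{\nu_I}$. Lemma \ref{lem:newton} therefore gives \eqref{eq:recop} for $(A,B)$.

For a general pair $g=(u,w)$ let $V=F_{<u}E_u$, or $V=G_J$ if $u=A$. Then $V$ conjugates $h(Z^u)$ to $h_u$, and Proposition \ref{prop:finite} gives $F_{<w}=V\,g(\Phi)$ and $F_{<u+w}=V\,g\alpha(\Phi)$. So the homomorphism $U\mapsto V\,g(G_J^{-1}UG_J)\,V^{-1}$ sends $h_A,h_B,h_{A+B}$ to $h_u,h_w,h_{u+w}$. This proves \eqref{eq:recop}.

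Each map $h\mapsto h_v$ is a homomorphism, and the $e_r$ generate $\Lambda$. By induction on Farey pairs, every $h_v$ is a polynomial in Macdonald operators and multiplication operators. The last assertion follows by the same induction from Lemma \ref{lem:ev}, since \eqref{eq:recmat} and \eqref{eq:recop} are the same recursion.
\end{proof}

Define
\[
\mathcal E_v(z)=\exp\Big(\sum_{k\ge1}\frac{c_k}k\frac{z^k}{1-z^k}(\chi_k)_v\Big),\quad
W(p,s)=\oprod_{A<v<B}\mathcal E_v(\z^v),\quad
\mathcal G_p(x)=\prod_{m\ge1}\prod_{i,j=1}^NG\Big(p^m\frac{x_j}{x_i}\Big).
\]

\begin{proposition}\label{prop:poly}
For generic $q,t$, and also at level $K$, every dominant weight $\lambda$ satisfies
\[
P_\lambda(x|p,s):=x^\lambda f(x,p|\xi_\lambda,s)=\mathcal G_p(x)\,W(p,s)P_\lambda(x).
\]
The coefficient of each power of $p$ is a symmetric Laurent polynomial in $x$ whose coefficients are rational in $s$.
\end{proposition}
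\begin{proof}
Separating the factors with $j\le N$ gives $\widehat G=\mathcal G_p(X)G_J$ and
\[
\widehat E_v=E_v\prod_{m\ge1}\prod_{i,j=1}^NE(\z^{mv}Z_j^v/Z_i^v)=F_{<v}^{-1}\,\mathcal E_v(\z^v)\,F_{<v}\,E_v .
\]
So Theorem \ref{th:factor} telescopes to $f(X,p|Y,s)=\mathcal G_p(X)W(p,s)F$. On both sides, the coefficient of $p^as^bX^d$ is a rational function of $Y$. Its $Y$-dependent denominators are of the form $1-q^lY_j/Y_i$ with $1\le i<j\le N$, and they do not vanish at $Y=\xi_\lambda$ in either case. We may therefore apply the identity to $x^\lambda$ and use (ii).

By the definition of $f$, the coefficient of $p^ax^\nu$ in $P_\lambda(x|p,s)$ is rational in $s$. It vanishes unless $\nu\le\lambda+a(1,0,\dots,0,-1)$ in the dominance order. By the formula just proved, the set of $\nu$ that occur is symmetric, so it is finite.
\end{proof}

\begin{theorem}\label{th:laumon}
At level $K$ let
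\[
\mathsf L_{\mu\lambda}(p,s)=\frac{P_\lambda(\xi_\mu|p,s)}{\mathcal G_p(\xi_\mu)},\qquad\lambda,\mu\in\mathcal P_K .
\]
For generic $(Q,s)$ with $|s|\ne1$, this series in $p$ converges near $p=0$ to $\Pi(A,-B)\,\sP$. It thus continues meromorphically to $|p|<1$, and there
\[
\widehat S\propto\mathsf L(p,s)\,\Delta\,\mathsf C\circ\widehat\delta_{(p,s)\mapsto(1/s,p)},
\]
where $\Delta$ is the constant diagonal matrix of Proposition \ref{prop:kir}.
\end{theorem}
\begin{proof}
Proposition \ref{prop:poly} and Lemma \ref{lem:recop} give $\mathsf L=\sW\sP$ as series in $p$ and $s$. By \eqref{eq:cut}, $\mathsf X=\mathsf L\sP^{-1}$ solves
\[
\mathsf X(p,s)=U(p,s)\,{}^\beta\mathsf X(ps,s),\qquad\mathsf X(0,s)=1,\qquad U={}^\alpha\sW(p,ps)\,\sE_{A+B}(ps).
\]
Here $U$ is a series in $p$ with coefficients polynomial in $s$, and $U(0,s)=1$. For generic $s$ the operators $1-s^a\Ad\sM(\beta)$ with $a\ge1$ are invertible. So this equation has only one solution as a power series in $p$.

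When $|p|,|ps|<1$ we have $U=\Pi(A,A+B)$. Since $\beta A=A+B$ and $\beta B=B$, Lemma \ref{lem:cocycle} shows that $\Pi(A,-B)$ satisfies the same equation, both for $|s|<1$ and for $|s|>1$. By \eqref{eq:chambers} and Proposition \ref{prop:cont}, it is holomorphic near $p=0$ with value $1$. Hence its Taylor series is $\mathsf X$. Finally, $\sS^{-1}\propto\sS\mathsf C=\sP\Delta\mathsf C$.
\end{proof}

\section{Rank one}\label{sec:rankone}

Let $N=2$ and label the dominant weights by $j=0,1,2,\dots$, so that $\sT_j=q^{j^2/4}t^{j/2}$.

\subsection{The level $K=2$}
Here $q=Q^4$ and $t=-Q^{-4}$. The matrix $\sT^{-1}$ is $\diag(1,-\mathrm iQ,-1)$, and the columns of $\sP$ are proportional to $(1,1,1)$, $(1,0,-1)$, $(1,-1,1)$. We use the usual plethystic exponential $\pexp(\phi)=\exp\sum_k\phi(Q^k,p^k,s^k)/k$. Put $\eta=Q^8-Q^{-8}$ and $\epsilon=\diag(1,0,1)$. Treating odd and even $k$ separately in the defining sums gives
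\[
\sE_A(z)=\pexp\Big(-\eta\,\frac{2z^2+\epsilon z}{1-z^2}\Big),\qquad
\diag\big(\mathcal G_p(\xi_\mu)\big)=\pexp\Big(-\frac{2Q^8p^2+\epsilon(Q^8-1)p}{1-p^2}\Big).
\]
Let $\epsilon_v={}^g\epsilon$ for $v=gA$. The matrices $1-\epsilon_A$, $1-\epsilon_B$, $1-\epsilon_{A+B}$ are the coordinate projectors of the basis $(0,1,0)$, $(1,0,-1)$, $(1,0,1)$. The matrices $\sM(\alpha)$ and $\sM(\beta)$ permute them as $\alpha$ and $\beta$ permute the nonzero vectors modulo $2$. So all the $\sE_v$ commute, and summing over the quadrant gives
\begin{equation}\label{eq:W2}
\sW(p,s)=\pexp\Big(-\eta\,ps\,\frac{2ps+\epsilon_{A+B}+s\,\epsilon_A+p\,\epsilon_B}{(1-p^2)(1-s^2)}\Big).
\end{equation}

The three eigenvalues of \eqref{eq:W2} are the three plethystic factors in the matrix $D_B(ps,s)$ of \cite{AS}, read with the above convention for $\pexp$ and with the names $p,s$ exchanged. Our $\widehat D_A$ and $\widehat D_B$ are the operators of that paper, up to a constant diagonal change of basis and scalar factors that are locally independent of $p,s$. Likewise $\Psi(\mathcal A')$ is their matrix algebra, since both are generated by the $SL(2,\Z)$-orbit of $[e_1]_A$.

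Multiplying \eqref{eq:W2} by $\mathcal G_p$ and using Theorem \ref{th:laumon}, we obtain the following closed formulas.

\begin{corollary}
For $N=K=2$ we have $P_1(\xi_1|p,s)=0$, and otherwise
\[
P_\lambda(\xi_\mu|p,s)=P_\lambda(\xi_\mu)\,\pexp\Big(-\frac{\phi_1p+\phi_2p^2}{(1-p^2)(1-s^2)}\Big),
\]
where
\[
\begin{array}{c|c|c}
&\phi_1&\phi_2\\ \hline
\mu,\lambda\in\{0,2\}&(Q^4-Q^{-4})(Q^4+s^2Q^{-4})&(s+2)Q^8-(2s^2+s)Q^{-8}\\
\mu=1,\ \lambda\in\{0,2\}&(Q^8-Q^{-8})\,s&(s+2)Q^8-(2s^2+s)Q^{-8}\\
\mu\in\{0,2\},\ \lambda=1&(Q^4-Q^{-4})(Q^4+sQ^{-4})(1+s)&2(Q^8-s^2Q^{-8})
\end{array}
\]
\end{corollary}
This is the conjecture of \cite[\S6]{AS} in corrected form. The prefactors and the terms with $\phi_1$ agree with the functions $\psi_{\mu+1,\lambda+1}$ printed there. The second plethystic factor of each of those functions has to be replaced by the term with $\phi_2$, and the character has to be specialized as in Proposition \ref{prop:poly}.

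\subsection{Elliptic Cherednik--Macdonald--Mehta identities}
Now let $q>1$ be real and $t=q^m$ with $m$ a positive integer. Both $P_j$ and $W$ are regular at these values, so the formula of Proposition \ref{prop:poly} specializes to them. With $x_1=x_2^{-1}=e^u$ and $\theta_p(z)=(z;p)_\infty(p/z;p)_\infty$, put
\[
\mathcal I_p(\phi)=\int_{\mathbb R}\phi(x)\prod_{l=0}^{m-1}\theta_p(q^le^{2u})\,\theta_p(q^le^{-2u})\;e^{-u^2/\log q}\,du .
\]
Cherednik's identity \cite{Ch97} states that $\mathcal I_0(P_iP_j)=\mathcal I_0(1)\,\sT_i\sT_j\,P_i(\xi_0)P_j(\xi_i)$.

\begin{theorem}
As formal power series in $p$,
\[
\mathcal I_p\big(P_i(x|p,p/s)\,P_j(x|p,s)\big)=\mathcal I_0(1)\,C(p)\,\sT_i\sT_j\,P_i(\xi_0)\,\frac{P_j(\xi_i|p/s,s)}{\mathcal G_{p/s}(\xi_i)},
\]
where $\displaystyle C(p)=\exp\sum_{k\ge1}\frac2k\,\frac{(1-t^k)(1+q^kt^{-k})}{1-q^k}\,\frac{p^k}{1-p^k}$.
\end{theorem}
Since $P_j(x|p,0)=\mathcal G_p(x)P_j(x)$, this is Conjecture 6 of \cite{Sha} with the centre of mass integrated out.
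\begin{proof}
Define $\gamma P_j=\sT_jP_j$, and a bilinear form on $\Lambda$ by $(P_i,\phi)=P_i(\xi_0)\phi(\xi_i)$. Cherednik's identity reads $\mathcal I_0(\phi\phi')=\mathcal I_0(1)(\gamma\phi,\gamma\phi')$, and the form is symmetric \cite[VI.6]{Mac}. Put $O_v=(e_1)_v$. By \eqref{eq:newton2} and \eqref{eq:recop},
\[
O_{u+w}=\frac{q^{1/4}O_wO_u-q^{-1/4}O_uO_w}{q^{1/2}-q^{-1/2}} .
\]
The operators $O_A$ and $O_B$ are adjoint to each other. By the recursion, $O_{(a,b)}$ is adjoint to $O_{(b,a)}$. Next, $O_AP_j$ is a combination of $P_{j\pm1}$, and passing from $O_A$ to $O_{A+B}$ multiplies its two terms by $\sT_{j\pm1}/\sT_j$. So $\gamma O_A\gamma^{-1}=O_{A+B}$. As $\gamma$ commutes with $O_B$, the recursion gives $\gamma O_v\gamma^{-1}=O_{\beta v}$ for all $v$ in the first quadrant.

Put $p'=p/s$ and work with power series in $p'$ and $s$. This suffices, since the coefficient of each power of $p$ on either side is rational in $s$. Comparing logarithms shows that $\mathcal I_p(\mathcal G_p^2\,\phi)=C(p)\,\mathcal I_0(\mathcal E_A(p)\phi)$. So the left hand side of the theorem is $\mathcal I_0(1)C(p)$ times
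\[
\big(\gamma W(p,p')P_i,\ \gamma\,\mathcal E_A(p)W(p,s)P_j\big)=\sT_i\sT_j\,\big(P_i,\ W_1\,\mathcal E_{A+B}(p's)\,W_2\,P_j\big),
\]
where $W_1$ is adjoint to $\gamma W(p's,p')\gamma^{-1}$ and $W_2=\gamma W(p's,s)\gamma^{-1}$. Each $\mathcal E_v$ is the same power series in $O_v$. By the previous paragraph, $W_1$ and $W_2$ are the parts of the product $W(p',s)$ with $v<A+B$ and with $v>A+B$. Hence the last pairing is $P_i(\xi_0)\,(W(p',s)P_j)(\xi_i)$, and Proposition \ref{prop:poly} finishes the proof.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

The elliptic deformation of \cite{AS} exists in type $A$ for every rank and level, and in all cases its $S$-matrix is given by the character of affine Laumon space. We have not settled the following questions.

\smallskip
\paragraph{\textbf{Relations.}} We have not determined the kernel of $\Psi$. It is nonzero, since matrices satisfy polynomial identities. A description of it would be the natural analogue of the finer relations found for $K=2$ in \cite{AS}.

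\smallskip
\paragraph{\textbf{Felder--Varchenko functions and knots.}} Equation \eqref{eq:cut} has the same shifts of parameters as the $q$-deformed heat equation of \cite{FV}. We do not know whether the action extends to $SL(3,\Z)$. Theorem \ref{th:modular} also makes the elliptic torus knot amplitudes proposed in \cite{AS} available for all $N$ and $K$, and their topological meaning is open.

\end{document}
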